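\documentclass[11pt,twoside]{amsart}

\usepackage{amssymb,latexsym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ffi}{\varphi}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\EXP}{\mathsf{EXP}}
\newcommand{\NEXP}{\mathsf{NEXP}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}

\begin{document}

\title[Pure $f$-vectors and pure $O$-sequences]{Recognizing pure $f$-vectors and pure $O$-sequences is NEXP-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The theorems of Macaulay and of Kruskal and Katona characterize the rank vectors of order ideals of monomials and of simplicial complexes. The problem of finding such a characterization in the pure case goes back to work of Stanley from 1977. We show that no efficiently checkable characterization exists. More precisely, deciding whether a sequence of integers, written in binary, is a pure $O$-sequence is complete for nondeterministic exponential time, and the same is true for $f$-vectors of pure simplicial complexes. It follows, without any unproved hypothesis, that neither problem is in $\NP$ or in $\coNP$. The main tool is a construction that stores the $f$-vectors of many induced subcomplexes of an unknown complex in a single pure $f$-vector. As applications, we consider Hilbert functions of monomial level algebras and of equidimensional Stanley-Reisner rings, and the existence of pure analogues of compressed complexes.
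\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal O$ be a finite non-empty set of monomials that is closed under taking divisors, and let $h_i$ be the number of its elements of degree $i$. If all maximal elements of $\mathcal O$ have the same degree $e$, then $(h_0,\ldots,h_e)$ is called a {\em pure $O$-sequence}. These are the Hilbert functions of Artinian level algebras defined by monomials. If the monomials are squarefree, then $\mathcal O$ is a pure simplicial complex, and the sequence is called a {\em pure $f$-vector}. Without purity, the possible sequences are described by the theorems of Macaulay and of Kruskal and Katona (see \cite{St96}). Both descriptions can be tested in time polynomial in the number of digits of the sequence.

The problem of characterizing pure $O$-sequences originates in \cite{St77}. Together with its squarefree version, it is the subject of the monograph \cite{BMMNZ} and of the survey \cite{MNZ}. Necessary conditions were found by Hibi \cite{Hibi} and Hausel \cite{Hausel}, the possible first halves of pure $O$-sequences are determined in \cite{BMMNZ}, and the case $e=3$ is treated in \cite{CKK}.

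A complete answer has long been thought to be out of reach, and there is good evidence for this. For instance, the existence of a projective plane of a given order is equivalent to the purity of an explicit vector \cite{Bj}; pure $f$-vectors can have any number of peaks \cite{PZ}; and the interval property proposed in \cite{BMMNZ} fails both for pure $O$-sequences \cite{CV} and for pure $f$-vectors \cite{PZ}. However, none of these facts rules out a numerical criterion. Nevo \cite{Nevo1} suggested measuring sets of $f$-vectors by the complexity of their membership problem. For certain problems on face and flag vectors of polytopes, lower bounds that depend on standard conjectures are given in \cite{Nevo2} and \cite{Bal}. We know of no published lower bound for pure $f$-vectors or pure $O$-sequences.

In this paper we determine the complexity of both recognition problems: {\em they are $\NEXP$-complete} (Theorem \ref{thm:main}). Here $\NEXP$ is the class of problems solvable in nondeterministic time $2^{n^{O(1)}}$, the entries of the sequence are written in binary, and its length is part of the input. Since $\NP\neq\NEXP$ is a theorem, the result rules out unconditionally any characterization that can be tested in polynomial time. This remains true if the criterion may quantify existentially over auxiliary data of polynomial size.

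The proof has two parts. In \S\ref{sec:formulas} we translate an $\NEXP$-complete problem about Boolean formulas into the following question: is there a complex with a given $f$-vector that has induced subcomplexes with certain other given $f$-vectors? The difficulty is that these vectors must be written down without knowing a solution. Barrington's branching programs make this possible.

In \S\ref{sec:gluing} we combine such a list into one pure $f$-vector, and we deduce the main theorem. To do this we glue simplices to the complex along blocks of new vertices of widely different sizes. In terms of facet ideals, inserting a block replaces a variable by a monomial. This is an instance of specializing a monomial ideal by a regular sequence of forms of different degrees, as in \cite[Lemma 3.1]{GHMN}; we need only its effect on face numbers, which we compute directly. The real work lies in the converse. We must show that {\em every} pure complex with the resulting $f$-vector contains a solution, although it may have exponentially many facets and much cancellation may occur in its $f$-vector.

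The final section contains the unconditional lower bounds and some algebraic and combinatorial consequences.


\section{Boolean formulas and the face numbers of induced subcomplexes}
\label{sec:formulas}

A {\em complex} on a finite set $V$ is a non-empty family $\Delta$ of subsets of $V$ that is closed under inclusion. We write $\langle V\rangle$ for the full simplex, $*$ for the join, and $\Delta[U]$ for the subcomplex induced on $U\subseteq V$. For $T\subseteq V$ set
\[
f(\Delta)=\sum_{\sigma\in\Delta}x^{|\sigma|} \quad\text{ and }\quad f_T(\Delta)=\sum_{T\subseteq\sigma\in\Delta}x^{|\sigma|}.
\]
We call $f(\Delta)$ the {\em face polynomial} of $\Delta$. By inclusion-exclusion,
\begin{equation}\label{eq:IE}
f(\Delta[V\setminus T])=\sum_{S\subseteq T}(-1)^{|S|}f_S(\Delta), \qquad f_T(\Delta)=\sum_{S\subseteq T}(-1)^{|S|}f(\Delta[V\setminus S]).
\end{equation}
A complex is {\em separated} if all its facets have the same size $d$ and any two of them share at most $d-2$ vertices.

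We will use two results from complexity theory. Let
\[
\Phi(z,\alpha_1,\alpha_2,\alpha_3,t_1,t_2,t_3)
\]
be a Boolean formula, where $z\in\{0,1\}^r$, $\alpha_i\in\{0,1\}^n$ and $t_i\in\{0,1\}$. A {\em solution} of $\Phi$ is a function $\omega:\{0,1\}^n\to\{0,1\}$ such that
\[
\Phi(z,\alpha_1,\alpha_2,\alpha_3,\omega(\alpha_1),\omega(\alpha_2),\omega(\alpha_3))
\]
is true for all $z,\alpha_1,\alpha_2,\alpha_3$.

\begin{thm}[{Babai, Fortnow and Lund \cite[Proposition 4.2]{BFL}}] \label{thm:BFL}
Deciding whether $\Phi$ has a solution is $\NEXP$-complete under polynomial-time many-one reductions.
\end{thm}

The second result is Barrington's theorem \cite{Bar}, applied to the negation of a formula after reducing its depth as in \cite{Spira}.

\begin{thm}\label{thm:Barrington}
Given a Boolean formula $\Psi(\xi_1,\ldots,\xi_q)$, one can compute in polynomial time indices $i_1,\ldots,i_\ell$ and permutations $\pi_k^0,\pi_k^1$ of $\{1,\ldots,5\}$, for $1\le k\le \ell$, such that $\pi_\ell^{\xi_{i_\ell}}\circ\cdots\circ\pi_1^{\xi_{i_1}}$ is the identity if $\Psi(\xi)$ is true and is a $5$-cycle otherwise.
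\end{thm}

We first express solvability by the numbers of faces containing certain small sets. A random starting point hides the intermediate states of the branching program; this idea is familiar from cryptography \cite{Kilian}.

\begin{prop}\label{prop:stars}
Given $\Phi$, one can compute in polynomial time an integer $h\geq 2$, a set $W$ with $|W|\le 10h$, a family $\cT$ of subsets of $W$ of size at most $4$ that is closed under inclusion and contains all singletons, and polynomials $P_T\in\ZZ[x]$ for $T\in\cT$, with the following properties.
\begin{enumerate}
\item If $\Phi$ has a solution, then there is a separated complex $\Sigma$ with vertex set $W$ and facets of size $2h$ such that $f_T(\Sigma)=P_T$ for all $T\in\cT$.
\item If some complex $\Sigma$ on $W$ satisfies $f_T(\Sigma)=P_T$ for all $T\in \cT$, then $\Phi$ has a solution.
\end{enumerate}
\end{prop}

\begin{proof}
Put $s=n+2$. For $i=1,2,3$ consider a block of $s$ variables $(\alpha_i,e_i,e_i')$, and let $t_i$ stand for $e_i+e_i'$ modulo $2$. We call $\alpha_i$ the address and $t_i$ the value of the block. Let $\Psi$ be the conjunction of $\Phi$ and the three implications $\alpha_i=\alpha_j\Rightarrow t_i=t_j$. It is a formula in $q=r+3s$ variables $\xi_1,\ldots,\xi_q$. We claim that $\Phi$ has a solution if and only if
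\begin{equation}\label{eq:box}
\begin{gathered}
\text{there are sets } \cG_1,\cG_2,\cG_3\subseteq\{0,1\}^s \text{ of size } 2^{n+1} \text{ such that}\\
\Psi \text{ is true on } \{0,1\}^r\times \cG_1\times \cG_2\times \cG_3.
\end{gathered}
\end{equation}
If $\omega$ is a solution, take each $\cG_i$ to be $\cG_\omega=\{(\alpha,e,e') \mid e+e'\equiv\omega(\alpha) \bmod 2\}$. Conversely, assume \eqref{eq:box}, and let $n_i(\alpha)\le 4$ be the number of elements of $\cG_i$ with address $\alpha$. If two of the numbers $n_i(\alpha)$ are non-zero, then all the elements counted have the same value, so each $n_i(\alpha)$ is at most $2$. Hence $\sum_i n_i(\alpha)\le 6$ in all cases. Summing over $\alpha$ shows that equality always holds. Thus each address occurs in all three sets with one common value $\omega(\alpha)$, and $\omega$ is a solution.

Apply Theorem \ref{thm:Barrington} to $\Psi$. Appending trivial steps, we may assume $\ell\ge q$. Put $h=q+\ell$. Let $X$ be the disjoint union of $h$ {\em classes}: for each variable $\xi_i$ the two {\em literals} $(i,0),(i,1)$, and for each $k\in\ZZ/\ell\ZZ$ the five {\em states} $[k,1],\ldots,[k,5]$. The {\em forbidden sets} are the pairs inside a class and the triples
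\[
\{[k,a],\ (i_k,\varepsilon),\ [k+1,a']\} \quad\text{ with } a'\neq\pi_k^\varepsilon(a).
\]
A {\em run} is an $h$-subset of $X$ that contains no forbidden set. It has one element in each class, so it consists of an assignment $\xi$ and the trajectory of a fixed point of the corresponding product of permutations. Therefore an assignment belongs to five runs if it satisfies $\Psi$, and to none otherwise.

Let $L_i$ be the set of the $2s$ literals of the $i$-th block. We regard assignments to this block as $s$-subsets of $L_i$. For an arbitrary function $\omega$, let $J_i$ be the complex that consists of $\cG_\omega$ and all subsets of $L_i$ of size less than $s$. Put
\[
J=J_1*J_2*J_3*\langle X\setminus(L_1\cup L_2\cup L_3)\rangle,
\]
and let $J_{<h}$ consist of the faces of $J$ of size less than $h$. The last factor of $J$ has at least $5\ell\geq h$ vertices, so all facets of $J_{<h}$ have size $h-1$. Take a new vertex $v$, and let $\Sigma_0$ be the union of $\langle v\rangle *J_{<h}$ and the set of runs that lie in $J$. This is a pure complex with vertex set $X_0=X\cup\{v\}$ and facets of size $h$.

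Let $\cT_0$ consist of all subsets of the sets $T\cup\{v\}$, where either $T$ is forbidden, or $T=\{a,a'\}$ with $a\in L_i$ and $a'\in X\setminus L_i$ for some $i$. If $T\in\cT_0$ and $v\notin T$, then
\begin{equation}\label{eq:stars}
f_{T\cup\{v\}}(\Sigma_0)=x\,f_T(J_{<h}), \qquad f_T(\Sigma_0)=(1+x)f_T(J_{<h})+\nu_Tx^h,
\end{equation}
where $\nu_T$ counts the runs in $J$ that contain $T$. The set $T\cap L_i$ is empty, one literal, or two opposite literals. Accordingly, it lies in $2^{n+1}$, $2^n$ or $0$ members of $\cG_\omega$. Since $f_T$ is multiplicative on joins, $f_T(J_{<h})$ does not depend on $\omega$ and can be computed in polynomial time.

Suppose that $\omega$ is a solution. Then $\nu_\emptyset=5\cdot2^{r+3(n+1)}$, and $\nu_T=0$ if $T$ is forbidden. Choose a run in $J$ uniformly at random. Each literal occurs with probability $1/2$, and $z$ and the three blocks are independent. For each $k$, the state at position $k$ is uniformly distributed and independent of the assignment. Hence, for the remaining $T\in\cT_0$ with $v\notin T$, the ratio $\nu_T/\nu_\emptyset$ is $1/2$ for one literal, $1/4$ for two literals, $1/5$ for one state, $1/10$ for a literal and a state, and
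\[
\tfrac1{10}\,|\{\varepsilon \mid \pi_k^\varepsilon(a)=a'\}| \quad\text{ for } T=\{[k,a],[k+1,a']\}.
\]
Whether or not $\Phi$ has a solution, we define $P^0_T$, for $T\in\cT_0$, by the right-hand sides of \eqref{eq:stars} with these values of $\nu_T$. Note that $x^{|T|}$ divides $P_T^0$.

Now let $\Sigma_0'$ be any complex on $X_0$ with $f_T(\Sigma_0')=P_T^0$ for all $T\in\cT_0$. We show that $\Phi$ has a solution. Since $s<h$, the coefficient of $x^s$ in $P_T^0$ counts $s$-element faces of $\langle v\rangle*J_{<h}$, for any choice of $\omega$. The only $s$-sets missing from this complex are the subsets of some $L_i$ that are not in $\cG_\omega$. Using $T=\{a,a'\}$ with $a\in L_i$ and $a'\in X_0\setminus L_i$, we see that every $s$-set that meets both $L_i$ and its complement is in $\Sigma_0'$. Using $T=\{a\}$, we then see that each $a\in L_i$ lies in exactly $2^n$ faces of size $s$ of $\Sigma_0'[L_i]$. So $\Sigma_0'[L_i]$ has $2^{n+1}$ faces of size $s$. Let $\cG_i$ be the set of those that are assignments.

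If $v\notin T$, the coefficient of $x^h$ in $P^0_T-P^0_{T\cup\{v\}}$ is $\nu_T$. Hence $\Sigma_0'[X]$ has $\nu_\emptyset$ faces of size $h$, and all of them are runs. They give at least $2^{r+3(n+1)}$ assignments that satisfy $\Psi$ and lie in $\{0,1\}^r\times\cG_1\times\cG_2\times\cG_3$. As $|\cG_i|\le2^{n+1}$, this proves \eqref{eq:box}.

It remains to make the complex separated. Let $W$ consist of the elements $a\in X_0$ and a twin $\bar a$ for each of them. The {\em double} of a complex on $X_0$ is the family of subsets of $W$ whose image in $X_0$ is a face. The double of a pure complex is separated. Put $\cT=\cT_0\cup\{\{\bar a\},\{a,\bar a\}\mid a\in X_0\}$. If $T\in\cT$ consists of $\beta$ pairs of twins and $\gamma$ further elements, and has image $T_0$, define
\begin{equation}\label{eq:double}
P_T=x^{2\beta}(x+x^2)^{\gamma}\,\frac{P^0_{T_0}(2x+x^2)}{(2x+x^2)^{\beta+\gamma}}.
\end{equation}
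The same rule computes $f_T$ of a double from $f_{T_0}$ of the original complex. So the double of $\Sigma_0$ proves (1).

Let $\Sigma$ be as in (2). By \eqref{eq:double}, $P_{\{a\}}(1)=P_{\{\bar a\}}(1)=2P_{\{a,\bar a\}}(1)$. Thus deleting $\bar a$ is a bijection from the faces containing both twins to the faces containing $a$ but not $\bar a$, and similarly with the twins exchanged. It follows that $\Sigma$ is the double of $\Sigma_0'=\Sigma[X_0]$. Now \eqref{eq:double} gives $f_T(\Sigma_0')=P_T^0$ for $T\in\cT_0$, and so $\Phi$ has a solution.
\end{proof}

In Proposition \ref{prop:stars}, each polynomial is attached to a named set of vertices. A single $f$-vector will not remember these names, so we arrange for the polynomials themselves to identify the sets.

A {\em list} consists of integers $1\le d<N$, subsets $U_1,\ldots,U_m$ of $[N]=\{1,\ldots,N\}$, and polynomials $g_1,\ldots,g_m\in\ZZ[x]$ of degree $d$, such that, with $N_j=|U_j|$,
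\begin{itemize}
\item[(i)] $U_1=U_2=U_3=[N]$ and $g_1=g_2=g_3$;
\item[(ii)] $g_j=1+N_jx+\cdots$, and $0\le g_j\le(1+x)^{N_j}$ coefficientwise;
\item[(iii)] $g_j(-1)\ne0$.
\end{itemize}
A complex $\Gamma$ on $[N]$ {\em realizes} the list if $f(\Gamma[U_j])=g_j$ for all $j$. It {\em weakly realizes} the list if $f(\Gamma)=g_1$ and each $g_j$ is the face polynomial of some induced subcomplex of $\Gamma$.

\begin{prop}\label{prop:list}
There is a polynomial-time algorithm that, given $\Phi$, either correctly reports that $\Phi$ has no solution or produces a list with the following properties.
\begin{enumerate}
\item If $\Phi$ has a solution, then a separated complex realizes the list.
\item If some complex weakly realizes the list, then $\Phi$ has a solution.
\end{enumerate}
\end{prop}

\begin{proof}
Take the data of Proposition \ref{prop:stars}, and put $d=2h+2$. Write $W=\{2,\ldots,w-1\}$ and $W_+=\{0,1\}\cup W$, so that $w\le5d$. For $a\in W_+$ set
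\[
\mu_a=22w\sum_{e=1}^6a^e(6w^6)^{e-1}, \qquad c_a=(d-1)\mu_a,
\]
and put $c(B)=\sum_{a\in B}c_a$. If $|B|\le6$, then $c(B)$ determines the first six power sums of $B$. By Newton's identities,
\begin{equation}\label{eq:Sidon}
|c(B)-c(B')|\ge22w \quad\text{ whenever } B\ne B' \text{ and } |B|=|B'|\le6.
\end{equation}
Let $\mu=\sum_a\mu_a$ and $y=2^{12}\mu d+1$. Take the complex of all subsets of size at most $d/2$ of a new $y$-set, and let $\Omega$ be its double. Its vertex set $Z$ has $2y$ elements, any two of which are adjacent. Choose $\mu$ pairwise disjoint $(d-1)$-subsets of the original $y$-set, and assign $\mu_a$ of them to each $a\in W_+$. Put $N=w+2y$, and identify $W_+\cup Z$ with $[N]$.

Suppose that $\Phi$ has a solution, and let $\Sigma$ be as in Proposition \ref{prop:stars}(1). Let $\Gamma$ be the union of $\Sigma_+=\langle 0,1\rangle*\Sigma$, of $\Omega$, and of the simplices $\langle\{a\}\cup C\rangle$, where $C$ is assigned to $a$. All facets have size $d$. A facet of the last kind meets any other facet in at most $d/2\le d-2$ vertices, so $\Gamma$ is separated. For $B\subseteq W_+$, the face polynomial of $\Gamma[[N]\setminus B]$ is
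\begin{multline*}
g_B=\sum_{k\le d/2}\binom yk(2x+x^2)^k+\mu\sum_{k>d/2}\binom{d-1}kx^k\\
+\sum_{a\in W_+\setminus B}\mu_a\,x\big((1+x)^{d-1}-1\big)+f(\Sigma_+[W_+\setminus B])-1.
\end{multline*}
Call $B\subseteq W_+$ {\em small} if $B\cap W\in\cT$; then $|B|\le6$. If $B$ is small, \eqref{eq:IE} expresses $f(\Sigma_+[W_+\setminus B])$ through the $P_T$. If $B=W_+$, this polynomial is $1$. For these $B$ we use the resulting formula as the definition of $g_B$, whether or not $\Phi$ has a solution. The list consists of the pairs $([N]\setminus B,g_B)$, with the pair for $B=\emptyset$ placed first and taken three times.

If $\Phi$ has a solution, then (i) and (ii) clearly hold. So does (iii). Indeed, $\Gamma$ has at most $\mu2^d+2^{5d}$ faces outside $\Omega$, whereas
\[
|f(\Omega)(-1)|=\binom{y-1}{d/2}\ge(2^{13}\mu)^{d/2}>\mu2^d+2^{5d}.
\]
Let $e_B$ be the coefficient of $x^2$ in $g_\emptyset-g_B$; it counts the edges of $\Gamma$ that meet $B$. Still assuming that $\Phi$ has a solution, and noting that $\mu_0=0$, we have:
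\begin{itemize}
\item[(a)] the coefficient of $x^2$ in $g_{W_+}$ is $\binom{2y}2$;
\item[(b)] $c(B)\le e_B\le c(B)+|B|w<2y-1$ for small $B$;
\item[(c)] $e_{\{0\}}=w-1$, and $e_{\{0\}}+e_{\{a\}}-e_{\{0,a\}}=1$ for $a\in W_+\setminus\{0\}$;
\item[(d)] $\sum_{B\subseteq T\cup\{0,1\}}(-1)^{|B|}g_B=x^2P_T$ for $T\in\cT$.
\end{itemize}
The algorithm checks that the data form a list and satisfy (a)--(d). If not, it reports that there is no solution. This gives (1).

To show (2), let $\Gamma'$ weakly realize the list. By (a), $\Gamma'$ has a set $Z'$ of $2y$ pairwise adjacent vertices. For each small $B$ there is a set $B^*$ of vertices whose deletion leaves a complex with face polynomial $g_B$. It has $|B|$ elements and meets $e_B<2y-1$ edges, so it is disjoint from $Z'$. In particular, for each $a\in W_+$ there is a vertex of degree $e_{\{a\}}$ outside $Z'$. These degrees are distinct by (b) and \eqref{eq:Sidon}, and there are only $w$ vertices outside $Z'$. So we may identify these vertices with $W_+$ in such a way that $a$ has degree $e_{\{a\}}$.

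Now the number of edges meeting $B^*$ lies between $c(B^*)-15$ and $c(B^*)+6w$. Together with (b), this gives $|c(B)-c(B^*)|\le6w+15$, and hence $B^*=B$. By (c), the neighbors of the vertex $0$ are exactly the other elements of $W_+$. Thus the link $\Sigma'$ of the edge $\{0,1\}$ in $\Gamma'$ is a complex on $W$. By \eqref{eq:IE} and (d), $f_T(\Sigma')=P_T$ for all $T\in\cT$. Proposition \ref{prop:stars}(2) completes the argument.
\end{proof}


\section{Gluing along large simplices and the main theorem}
\label{sec:gluing}

Throughout this section we write $u=1+x$. The face polynomial of a simplex on $k$ vertices is $u^k$. So the expansion of $f(\Delta)$ in powers of $u$ is a signed count of the intersections of facets of $\Delta$. In general these intersections cannot be recovered from it.

\begin{example}
A strip of five triangles has face polynomial $5u^3-4u^2$. The cone over a $4$-cycle has face polynomial $4u^3-4u^2+u$. Attaching a fifth triangle to it at one vertex adds $u^3-u$, and we obtain $5u^3-4u^2$ again.
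\end{example}

The next two lemmas control such cancellation. Fix an integer $b\ge100$. For a power series $a=\sum a_kx^k$ put
\[
\|a\|=\sum_k|a_k|(4b)^{-k}.
\]
This norm is submultiplicative, and Bernoulli's inequality gives $\|u^{\pm k}\|\le4/3$ for $0\le k\le b$. The first lemma is a version of the usual branching argument for hitting sets.

\begin{lem}\label{lem:norm}
Let $\Sigma$ be a complex on $V$ such that every facet omits at most $b$ elements of $V$. Then $\|u^{-|V|}f(\Sigma)\|\le2$.
\end{lem}

\begin{proof}
We use induction on $|V|$. Let $v_1,\ldots,v_k$, where $k\le b$, be the elements omitted by some facet. If $k=0$, the series is $1$. Otherwise put $V_i=V\setminus\{v_1,\ldots,v_i\}$ and $\Sigma_i=\{\tau\subseteq V_i\mid\tau\cup\{v_i\}\in\Sigma\}$. Either $\Sigma_i$ has no members, or it satisfies the hypothesis on $V_i$. Sorting the faces of $\Sigma$ by the first $v_i$ they contain, we get
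\[
u^{-|V|}f(\Sigma)=u^{-k}+\sum_{i=1}^kx\,u^{-i}\cdot u^{-|V_i|}f(\Sigma_i).
\]
The right-hand side has norm at most $\frac43+b\cdot\frac1{4b}\cdot\frac43\cdot2=2$.
\end{proof}

The second lemma says that a relation among such series can be cut at any large gap between the exponents. Its proof uses the classical device of multiplying by a peak function. It is essential that the gap is polynomial in $b$, while the number of terms may be exponential.

\begin{lem}\label{lem:cut}
Let $\Lambda$ be a set with at most $2^b$ elements. For $\lambda\in\Lambda$, let $a_\lambda\in\ZZ[[x]]$ satisfy $\|a_\lambda\|\le2$, and let $e_\lambda$ be an integer with $0\le e_\lambda\le2^b$. Assume that $\sum_\lambda u^{e_\lambda}a_\lambda=0$. If $\tau$ is an integer such that no $e_\lambda$ lies in the open interval $(\tau,\tau+b^7)$, then
\[
\sum_{e_\lambda\le\tau}u^{e_\lambda}a_\lambda\equiv0\pmod{x^{b+1}}.
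\]
\end{lem}

\begin{proof}
Put $K=4b^2$ and $J=512b^3K$, so that $J+K\le b^7$. Let $q_\lambda$ be the truncation of $a_\lambda$ to degrees less than $K$. Regard
\[
\psi=\Big(\frac{1+u}2\Big)^J \quad\text{ and }\quad \Pi=\psi\sum_\lambda u^{e_\lambda}q_\lambda
\]
as polynomials in $u$. We estimate $\Pi$ on the circle $|u|=1$. There we have $|x|\le2$ and $|\psi|=(1-|x|^2/4)^{J/2}\le1$.

If $|x|\le1/(8b)$, then all series converge and $|a_\lambda-q_\lambda|\le2^{1-K}$. The assumed relation gives $|\Pi|\le2^{b+1-K}$. If $|x|>1/(8b)$, then $|q_\lambda|\le2(8b)^K$ and
\[
|\psi|\le\exp\Big(-\frac{J}{512b^2}\Big)=\exp(-bK)\le(16b)^{-K},
\]
so the same bound holds. By Cauchy's estimate, each coefficient of $\Pi$ as a polynomial in $u$ has absolute value at most $2^{b+1-K}$.

Let $\Pi_-$ be the part of $\Pi$ that comes from the $\lambda$ with $e_\lambda\le\tau$. Its degree is less than $\tau+b^7$, and $\Pi-\Pi_-$ involves only powers $u^i$ with $i\ge\tau+b^7$. So the coefficients of $\Pi_-$ satisfy the same bound. Moreover, $\deg\Pi_-<2^{b+1}$. Expanding in $x$, we see that for $k\le b$ the coefficient of $x^k$ in $\Pi_-$ has absolute value at most
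\[
2^{(b+1)(k+1)}\cdot2^{b+1-K}\le2^{(b+1)(b+2)-4b^2}<1.
\]
On the other hand, $\Pi_-\equiv\psi\sum_{e_\lambda\le\tau}u^{e_\lambda}a_\lambda$ modulo $x^K$, and $\psi\equiv1$ modulo $x$. If the sum had a first non-zero coefficient in some degree $k\le b$, this integer would also be the coefficient of $x^k$ in $\Pi_-$. This is a contradiction.
\end{proof}

We can now store a list in one polynomial.

\begin{thm}\label{thm:glue}
Given a list, one can compute in time polynomial in $N$ and $m$ a polynomial $F\in\ZZ[x]$ with the following properties.
\begin{enumerate}
\item If a separated complex realizes the list, then $F$ is the face polynomial of a separated complex whose number of vertices is polynomial in $N$ and $m$.
\item If $F$ is the face polynomial of a pure complex, then some complex weakly realizes the list.
\end{enumerate}
\end{thm}

\begin{proof}
Write $g=g_1$, $M=m+1\geq 4$ and $Q=\binom M2$. Set
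\[
\rho=16NM,\qquad b=4\rho M^2,\qquad G=b^7,\qquad p=b^{10},\qquad D=2Mp.
\]
Assign the numbers $p+b^8,p+2b^8,\ldots,p+Qb^8$ bijectively to the pairs $0\le i<j\le m$, and call them $p_{ij}$. Put $p^*=p+Qb^8+N$ and $\epsilon=1/(32M^2)$. Then
\begin{equation}\label{eq:sizes}
2M/b\le\epsilon,\qquad p^*+b\le(1+\epsilon)p,\qquad p\ge32MG,\qquad D+b\le2^b.
\end{equation}
Let $g_{0j}=g_j$, and let $g_{ij}=u^{|U_i\cap U_j|}$ for $1\le i<j$. Define
\begin{equation}\label{eq:F}
F=u^{D-d}g+mu^D-E, \qquad E=\sum_{i<j}(u^{p_{ij}}-1)g_{ij}+g+\sum_{j=2}^mu^{N_j}.
\end{equation}
Note that $0\le E\le M^2u^{p^*}$ coefficientwise, that the coefficient of $x$ in $E$ is at least $Qp$, and that $F$ has degree $D$.

We begin with (1). Let $\Gamma$ be a separated complex realizing the list. Choose sets $A_0,\ldots,A_m$, disjoint from $[N]$, such that $|A_0|=D-d$, $|A_j|=D-N_j$ for $j\ge1$, $|A_i\cap A_j|=p_{ij}$, and no three of them have a common element. This is possible because $D-N\ge mp^*$. Let $\Delta$ be the union of the $M$ complexes $\langle A_0\rangle*\Gamma$ and $\langle A_j\cup U_j\rangle$. Its facets have size $D$, and facets of different parts share at most $p^*$ vertices. So $\Delta$ is separated.

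The face polynomials of the parts add up to $u^{D-d}g+mu^D$. A face not contained in $[N]$ lies in at most two parts, so these faces are overcounted by $\sum_{i<j}(u^{p_{ij}}-1)g_{ij}$. The subsets of $[N]$ are all faces, and they are overcounted by $g+\sum_{j\ge1}u^{N_j}-u^N$. Hence $f(\Delta)=F$.

To show (2), let $\Delta$ now be any pure complex with $f(\Delta)=F$. Its facets have size $D$. For real $x>0$ put $\ffi(x)=u^{-D}F$. We proceed in five steps.

\smallskip
{\em Step 1: The facets fall into at most $M$ clusters.} If $0<x\le1/(8N)$, then
\begin{equation}\label{eq:upper}
\ffi(x)\le m+u^N\le m+e^{1/8}<M+\tfrac17.
\end{equation}
Suppose there are $M+1$ facets any two of which share at most $D-\rho$ vertices. At $x=1/(8N)$ we have $u^\rho\ge4^M$, and Bonferroni's inequality gives
\[
\ffi(x)\ge M+1-\tbinom{M+1}24^{-M}>M+\tfrac12,
\]
contrary to \eqref{eq:upper}. So a maximal family of facets $F_1,\ldots,F_{M'}$ with this intersection property has $M'\le M$. Assign every facet of $\Delta$ to some $F_i$ with which it shares more than $D-\rho$ vertices. Let $\Delta_i$ be the complex generated by the facets assigned to $F_i$. We call it a {\em cluster}. Let $V_i$ be its vertex set, and put $c_i=|V_i|-D$.

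Each $v\in V_i\setminus F_i$ forms a face together with more than $D-\rho$ vertices of $F_i$. Counting the faces with exactly one vertex outside $F_i$ at $x=1/\rho$, we obtain $\ffi(x)\ge c_i\,x\,u^{-\rho}\ge c_i/(3\rho)$. By \eqref{eq:upper}, $c_i\le4\rho M$. Hence $\sum_ic_i\le b$.

For a non-empty set $S$ of indices, let $\Delta_S=\bigcap_{i\in S}\Delta_i$. Its vertex set is $\bigcap_{i\in S}V_i$, whose size we denote by $v_S$. A facet of $\Delta_S$ is an intersection of facets of the $\Delta_i$, so it omits at most $\sum_i c_i\le b$ of these vertices. By Lemma \ref{lem:norm},
\[
f(\Delta_S)=u^{v_S}a_S \quad\text{ with } a_S\in\ZZ[[x]] \text{ and } \|a_S\|\le2.
\]

\smallskip
{\em Step 2: We have $M'=M$, and $v_{ij}<D-G$ for $i\ne j$.} Take $x=1/(16G)$. Then $u^{2G}<8/7$ and $u^{D-p^*}\ge u^p\ge4^M$. So \eqref{eq:F} gives
\[
\ffi(x)\ge m+u^{-d}-M^24^{-M}\ge M-\tfrac3{16}.
\]
On the other hand,
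\[
\ffi(x)\le\sum_iu^{-D}f(\Delta_i)\le\sum_iu^{c_i}\le M'-1+u^b\le M'+\tfrac17.
\]
Hence $M'=M$. In this upper bound the faces of $\Delta_{ij}$ are counted at least twice. If $v_{ij}\ge D-G$, we may therefore lower it by $u^{-D}f(\Delta_{ij})\ge u^{-G-b}\ge7/8$, a contradiction.

\smallskip
{\em Step 3: Intersections of clusters.} From now on, congruences are modulo $x^{b+1}$. By inclusion-exclusion,
\begin{equation}\label{eq:relation}
\sum_{S\ne\emptyset}(-1)^{|S|+1}u^{v_S}a_S=u^{D-d}g+mu^D-\sum_{i<j}u^{p_{ij}}g_{ij}+L,
\end{equation}
where $L=\sum_{i<j}g_{ij}-g-\sum_{j\ge2}u^{N_j}$ has degree at most $N$. Let $N_{ij}$ be the coefficient of $x$ in $g_{ij}$. By (ii), $\|u^{-N_{ij}}g_{ij}\|\le16/9$. Thus, counting $mu^D$ as $m$ terms, \eqref{eq:relation} is a relation to which Lemma \ref{lem:cut} applies. It has at most $2^M+2M^2\le 2^b$ terms. The exponents on its right-hand side are $D+N-d$, $D$, the numbers $p_{ij}+N_{ij}$, and numbers that are at most $N$.

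By Step 2, no exponent lies in $(D-G,D)$. Cutting there gives
\begin{equation}\label{eq:top}
\sum_if(\Delta_i)\equiv u^{D-d}g+mu^D.
\end{equation}
Let $\delta(\sigma)$ be the number of clusters containing the face $\sigma$. Then \eqref{eq:top} says that
\begin{equation}\label{eq:excess}
\sum_{\sigma\in\Delta}(\delta(\sigma)-1)x^{|\sigma|}\equiv E.
\end{equation}
The complex $\Delta_{ij}$ has a face with at least $v_{ij}-b$ vertices. If $v_{ij}-b\ge p^*$, then the coefficient of $x^b$ in \eqref{eq:excess} yields
\[
\Big(\frac{v_{ij}-b}{p^*}\Big)^b\le\binom{v_{ij}-b}b\Big/\binom{p^*}b\le M^2\le4^M\le\Big(1+\frac{2M}b\Big)^b.
\]
Using \eqref{eq:sizes}, we conclude that in any case
\[
v_{ij}\le(1+\epsilon)^2p\le p+\frac p{16Q}.
\]
The coefficient of $x$ in \eqref{eq:excess} gives $\sum_v(\delta(v)-1)\ge Qp$, where $v$ runs over the vertices. Since $\sum_{i<j}v_{ij}=\sum_v\binom{\delta(v)}2$, we obtain
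\[
0\le\sum_v\binom{\delta(v)-1}2\le\sum_{i<j}v_{ij}-Qp\le\frac p{16}.
\]
Hence $v_S\le p/16$ if $|S|\ge3$, and $v_{ij}\ge15p/16$ for all $i\neq j$.

We can therefore cut \eqref{eq:relation} at $\tau=p/16$. This gives
\[
\sum_{\sigma\in\Delta}\binom{\delta(\sigma)-1}2x^{|\sigma|}=\sum_{|S|\ge3}(-1)^{|S|+1}f(\Delta_S)\equiv L.
\]
Comparing coefficients of $x^{N+1}$, we see that
\begin{equation}\label{eq:triple}
\text{a face that lies in three clusters has at most $N$ vertices.}
\end{equation}

Now fix $j\in[m]$, and put $e=p_{0j}+N_j$. The only exponents of \eqref{eq:relation} that can lie in $(e-(Q+1)G,e)$ or in $(e,e+(Q+1)G)$ are the $Q$ numbers $v_S$ with $|S|=2$. So each of these two intervals contains an open interval of length $G$, with integer endpoints, that is free of exponents. Cut at both and subtract. We find that $u^{p_{0j}}g_j$ is congruent to a sum of polynomials $f(\Delta_S)$ with $|S|=2$. By comparing constant terms, there is exactly one summand. Thus there is a pair $S_j$ such that
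\begin{equation}\label{eq:pair}
v_{S_j}=p_{0j}+N_j \quad\text{ and }\quad a_{S_j}\equiv u^{-N_j}g_j.
\end{equation}
The pairs $S_1,\ldots,S_m$ are distinct because the numbers $v_{S_j}$ are.

\smallskip
{\em Step 4: All clusters but one are simplices.} We have $a_S=1-\eta_Sx^2+\cdots$, where $\eta_S$ is the number of pairs of non-adjacent vertices of $\Delta_S$. Write $u^{-N}g=1-\eta x^2+\cdots$. Divide \eqref{eq:top} by $u^D$, and compare the coefficients of $x$ and $x^2$. This gives
\[
\sum_ic_i=N-d \quad\text{ and }\quad \sum_i\eta_i=\eta-\sum_{i<j}c_ic_j.
\]
By \eqref{eq:pair}, $\eta=\eta_{S_1}$. A pair that is non-adjacent in $\Delta_{S_1}$ is non-adjacent in one of the two clusters, so $\eta\le\sum_i\eta_i$. It follows that exactly one $c_i$ is non-zero. Call the corresponding cluster $\Theta$ and its vertex set $V$. All other clusters are simplices, so \eqref{eq:top} gives $u^{-|V|}f(\Theta)\equiv u^{-N}g$.

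Every pair $S_j$ involves $\Theta$. Otherwise $a_{S_j}=1$, and \eqref{eq:pair} gives $g_j=u^{N_j}$, contrary to (iii). Let $C_j$ be the intersection of $V$ with the vertex set of the other cluster of $S_j$. Then $\Delta_{S_j}=\Theta[C_j]$, and
\begin{equation}\label{eq:induced}
u^{-|C_j|}f(\Theta[C_j])\equiv u^{-N_j}g_j.
\end{equation}

\smallskip
{\em Step 5: The weak realization.} Let $Y\subseteq V$ be the union of the minimal non-faces of $\Theta$ of size at most $b$. Let $j\le3$. The complex $\Theta[C_j]*\langle V\setminus C_j\rangle$ contains $\Theta$, and by \eqref{eq:induced} the two face polynomials are congruent. So the two complexes have the same faces of size at most $b$, which implies $Y\subseteq C_j$. Therefore $Y$ is a face of three different clusters, and $|Y|\le N$ by \eqref{eq:triple}.

Put $\Gamma=\Theta[Y]$ and $Y_j=Y\cap C_j$. A subset of $V$ of size at most $b$ is a face of $\Theta$ if and only if its intersection with $Y$ is. Hence $f(\Theta[C_j])\equiv u^{|C_j|-|Y_j|}f(\Gamma[Y_j])$, and \eqref{eq:induced} becomes
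\[
u^{N_j}f(\Gamma[Y_j])=u^{|Y_j|}g_j.
\]
This is an equality because both sides have degree at most $2N\le b$. By (iii), $u$ does not divide $g_j$, so $|Y_j|\ge N_j$. Taking $j=1$, we get $|Y|=N$ and $f(\Gamma)=g$. In particular, $f(\Gamma[Y_j])$ has degree at most $d=\deg g_j$. Comparing degrees now gives $|Y_j|\le N_j$. Thus $f(\Gamma[Y_j])=g_j$ for all $j$, as desired.
\end{proof}

Combining this with the results of \S\ref{sec:formulas}, we obtain our main theorem.

\begin{thm}\label{thm:main}
The following problems are $\NEXP$-complete under polynomial-time many-one reductions. In both, the input is a finite sequence $(h_0,\ldots,h_e)$ of positive integers written in binary.
\begin{enumerate}
\item Is the sequence the $f$-vector of a pure simplicial complex?
\item Is the sequence a pure $O$-sequence?
\end{enumerate}
\end{thm}

\begin{proof}
Both problems are in $\NEXP$. Indeed, one guesses $h_e$ monomials of degree $e$ in $h_1$ variables, squarefree in the first case, and lists their at most $2^eh_e$ divisors.

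Given $\Phi$, apply Proposition \ref{prop:list} and then Theorem \ref{thm:glue}. We obtain a polynomial $F=\sum_{i=0}^Dh_ix^i$. If $\Phi$ has a solution, then $F$ is the face polynomial of a separated complex, and so
\begin{equation}\label{eq:ridges}
\text{all } h_i \text{ are positive and } h_{D-1}=Dh_D.
\end{equation}
If the algorithm of Proposition \ref{prop:list} reports that there is no solution, or if \eqref{eq:ridges} fails, we output $(1,1,2)$, which is not an $O$-sequence. Otherwise we output $(h_0,\ldots,h_D)$. Thus, if $\Phi$ has a solution, the output is a pure $f$-vector.

Conversely, suppose the output is a pure $O$-sequence. A monomial of degree $D$ has at most $D$ divisors of degree $D-1$, with equality only if it is squarefree. So \eqref{eq:ridges} forces all maximal monomials to be squarefree, as also happens for the sequences attached to projective planes (see \cite{BMMNZ}). Hence $F$ is the face polynomial of a pure complex. By Theorem \ref{thm:glue}(2) and Proposition \ref{prop:list}(2), $\Phi$ has a solution. Both claims now follow from Theorem \ref{thm:BFL}.
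\end{proof}


\section{Applications}

Our first application is the negative answer to the characterization problem. It does not rely on any conjecture.

\begin{cor}\label{cor:nochar}
Neither the set of pure $f$-vectors nor the set of pure $O$-sequences is in $\NP\cup\coNP$. Moreover, there is some $\theta>0$ such that neither set can be recognized in nondeterministic time $O(2^{n^\theta})$, where $n$ is the length of the input.
\end{cor}

\begin{proof}
By the nondeterministic time hierarchy theorem \cite{SFM}, some language in $\NEXP$ cannot be recognized in nondeterministic time $O(2^n)$. By Theorem \ref{thm:main}, it reduces to either set in time $O(n^k)$ for some $k$. So $\theta=1/(2k)$ has the required property. In particular, neither set is in $\NP$.

If one of them were in $\coNP$, then $\NEXP\subseteq\coNP\subseteq\EXP\subseteq\NEXP$. Since $\EXP$ is closed under complements, this would give $\NP=\NEXP$, contrary to what we have just shown.
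\end{proof}

Thus every system of necessary conditions for purity that can be tested in polynomial time is satisfied by infinitely many sequences that are not pure. Likewise, every such system of sufficient conditions misses infinitely many pure sequences.

For a second application we turn to Hilbert functions over an arbitrary field.

\begin{cor}\label{cor:Hilbert}
Given positive integers $H_0,\ldots,H_e$ in binary, each of the following problems is $\NEXP$-complete.
\begin{enumerate}
\item Is there an Artinian monomial level algebra of socle degree $e$ with this Hilbert function?
\item Is there an equidimensional Stanley-Reisner ring of dimension $e$ whose Hilbert function takes these values in degrees $0,\ldots,e$?
\end{enumerate}
\end{cor}

\begin{proof}
The first claim restates Theorem \ref{thm:main}(2). If $f(\Delta)=\sum h_ix^i$, then the Hilbert function of the Stanley-Reisner ring of $\Delta$ is $H_k=\sum_{i\ge1}h_i\binom{k-1}{i-1}$ for $k\ge1$ (see \cite[Chapter II]{St96}). This unitriangular transformation and its inverse can be computed in polynomial time. So the second claim follows from Theorem \ref{thm:main}(1).
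\end{proof}

\begin{rem}
The second problem is solvable in polynomial time if equidimensionality is dropped, by the Kruskal-Katona theorem. The same holds if it is strengthened to the Cohen-Macaulay property, by Stanley's description of the $h$-vectors of Cohen-Macaulay complexes \cite{St77}.
\end{rem}

As a third application we consider canonical representatives. By the Kruskal-Katona theorem, each $f$-vector is attained by a compressed complex. Its faces can be recognized by a Boolean circuit whose size is polynomial in the number of vertices. One should not expect a pure analogue.

\begin{cor}
Assume there is a constant $k$ such that every pure complex on $n\ge 2$ vertices has the same $f$-vector as a pure complex on $[n]$ whose faces are recognized by a Boolean circuit of size at most $n^k$. Then $\NEXP=\PSPACE$.
\end{cor}

\begin{proof}
If $\Phi$ has a solution, then the sequence produced in the proof of Theorem \ref{thm:main} is the $f$-vector of a pure complex with polynomially many vertices. In polynomial space one can run through all circuits of the allowed size, test whether each defines a pure complex, and count its faces. This decides whether $\Phi$ has a solution.
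\end{proof}

Finally, the dimension of our complexes grows with the input, and Step 1 in the proof of Theorem \ref{thm:glue} depends on this. Our results therefore leave the following question open.

\begin{question}
Fix $e$. Can pure $f$-vectors and pure $O$-sequences $(h_0,\ldots,h_e)$ be recognized in polynomial time?
\end{question}


\end{document}
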